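\documentclass[11pt,draftcls,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{{\bf E}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\eq}{\operatorname{eq}}
\newcommand{\ip}{\operatorname{ip}}
\newcommand{\out}{\operatorname{out}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Computing the Capacity of Finite-State Channels, With or Without Feedback, Is EXPSPACE-Complete}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the complexity of computing the capacity and the feedback capacity of finite-state channels with positive state transition probabilities. Both are obtained within $\eps$ by maximizing directed information over $O(1/\eps)$ channel uses, in time $2^{O(1/\eps)}$. We show that approximating either one is EXPSPACE-complete, even when the alphabets and a lower bound on the state transition probabilities are fixed.

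Two unconditional lower bounds hold for this class, for some $c>0$. Every algorithm needs memory $\eps^{-c}$, and for some channels every finite-state input within $\eps$ of capacity has at least $2^{\eps^{-c}}$ states. Unless exponential complexity classes collapse, the class admits neither an algorithm nor capacity-approaching codes of complexity polynomial in $1/\eps$. Without feedback, the hardness persists for channels whose only memory is the previous output, although their feedback capacity is a single-letter concave program.
\end{abstract}

\begin{IEEEkeywords}
directed information, feedback capacity, finite-state channels, computational complexity, Markov inputs, gap to capacity.
\end{IEEEkeywords}

\section{Introduction}

How hard is it to compute the capacity of a channel with memory, and how much of the past must a good input remember? For finite-state channels that forget their initial state, the classical method \cite{bbt,gallager,pwg} is to maximize mutual or directed information over a block of length $O(1/\eps)$. This gives the capacity within $\eps$, but it takes time $2^{O(1/\eps)}$ and produces an input with as many states.

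Better methods exist for special classes. When the channel depends on the past only through finitely many outputs (Class A in \cite{sck}), feedback capacity is a finite-dimensional concave program \cite{cb,ssp}. Stavrou, Charalambous and Kourtellaris \cite{sck} characterize the optimal inputs of these channels by sequential conditions. They attribute the slow progress elsewhere to the lack of a general method, and they propose channels with input memory as the next case. Unifilar channels admit a dynamic program with a finite-dimensional state \cite{pcvw} and bounds based on finite graphs \cite{spp}. For hidden states, the known dynamic programs have an infinite-dimensional state \cite{tm,cls}. Without feedback, one usually optimizes Markov inputs of increasing order \cite{vkal,cs}, although some nearly memoryless channels have a single-letter capacity \cite{zcw}.

The known negative results address other questions. Capacity is uncomputable over all finite-state channels, with and without feedback \cite{epg,gbsp}, but the proofs use arbitrarily persistent memory. Exact comparison of feedback capacity with a threshold is studied in \cite{majumdar}. These results leave open whether an efficient general method exists for channels that mix rapidly. In this paper we show that it does not.

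\subsection{Main Problem}

A finite-state channel is a kernel $q(y,s'|x,s)$ on finite alphabets ${\cal X},{\cal Y},{\cal S}$. We call it \emph{$\delta$-mixing}, where $\delta>0$, if
\begin{equation}
q(y,s'|x,s)\ge\delta\,q(y|x,s)\qquad\text{for all }x,y,s,s'.
\end{equation}
Its capacity $C$ and feedback capacity $C^{FB}\ge C$ are the limits of the maximal directed information per channel use, where
\begin{equation}
I(X^n\to Y^n)=H(Y^n)-\sum_{t=1}^nH(Y_t|X^t,Y^{t-1}).
\end{equation}
A \emph{$K$-state input} has a memory $A_t$ with $K$ values. It draws $X_t$ given $A_{t-1}$, and then $A_t$ given $(A_{t-1},X_t,Y_t)$, by rules that may vary with $t$. Its \emph{rate} is $\limsup_n I(X^n\to Y^n)/n$. This covers Markov and hidden Markov inputs, with or without feedback.

Our objective is to determine the resources needed to compute $C$ and $C^{FB}$ within $\eps$, and the number of states needed to come within $\eps$ of them.

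\subsection{Contributions and Main Results}

\subsubsection{Complexity of Capacity}
In the following statements, ${\cal Q}$ is the class of all $\delta$-mixing channels on certain fixed alphabets, for a certain fixed $\delta$. The constant $c>0$ is also fixed.

\begin{theorem}(Complexity of capacity and feedback capacity)\label{thm:main}
\begin{itemize}
\item[(a)] For every $\delta$-mixing channel with rational entries, $C$ and $C^{FB}$ can be computed within $\eps$ using memory polynomial in $1/\eps$, $1/\delta$ and the description length.
\item[(b)] For every language ${\cal L}\in\mathrm{EXPSPACE}$, a polynomial-time algorithm maps each word $w$ to a rational channel in ${\cal Q}$ and rationals $R$ and $\eps>0$ such that
\[
w\in{\cal L}\ \Longrightarrow\ C\ge R+\eps,\qquad\quad w\notin{\cal L}\ \Longrightarrow\ C^{FB}\le R .
\]
Hence approximating either capacity, with $\eps$ given in binary, is EXPSPACE-complete.
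\item[(c)] Every algorithm that approximates $C$ or $C^{FB}$ on ${\cal Q}$ uses memory at least $\eps^{-c}$ on infinitely many instances of length $O(\log(1/\eps))$. None runs in time polynomial in $1/\eps$ and the description length unless $\mathrm{EXP}=\mathrm{EXPSPACE}$.
\end{itemize}
\end{theorem}

\subsubsection{Complexity of Inputs and Codes}
The next result involves no complexity assumption.

\begin{theorem}(Memory of nearly optimal inputs)\label{thm:states}
For every sufficiently small $\eps$ there is a channel in ${\cal Q}$ on which every finite-state input of rate at least $C-\eps$, even one using feedback, has at least $2^{\eps^{-c}}$ states. Conversely, on every channel in ${\cal Q}$, inputs with $2^{O(1/\eps)}$ states come within $\eps$ of $C$ without feedback, and within $\eps$ of $C^{FB}$ with feedback.
\end{theorem}

In particular, Markov inputs need order $\Omega(\eps^{-c})$, although the channel forgets at a fixed geometric rate.

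Polar codes come within $\eps$ of capacity with complexity polynomial in $1/\eps$ on symmetric memoryless channels \cite{gx} and on additive hidden Markov noise channels \cite{gns}. The next result is an obstruction to extending this to general finite-state channels. Here $\mathrm{MA}_{\mathrm{EXP}}$ is the exponential-time version of the Merlin--Arthur class, so the conclusion is the exponential analogue of $\mathrm{PSPACE}=\mathrm{MA}$.

\begin{corollary}(No polynomial gap to capacity)\label{cor:codes}
Suppose there is a constant $b$ with the following property. For every $\eps<1/2$, every channel in ${\cal Q}$ has a feedback code of block length at least $1/\eps$, rate at least $C-\eps$ and error probability at most $\eps$, whose encoder and decoder are Boolean circuits of size at most $\eps^{-b}$. Then $\mathrm{EXPSPACE}=\mathrm{MA}_{\mathrm{EXP}}$.
\end{corollary}

\subsubsection{Channels of Class A}
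For the channels of \cite{sck}, feedback changes the nature of the problem.

\begin{theorem}(Unit output memory)\label{thm:classA}
There are fixed alphabets on which approximating the capacity without feedback of indecomposable channels $q(y_t|y_{t-1},x_t)$ is EXPSPACE-hard. On the hard instances, the feedback capacity is the value of a concave program of fixed dimension.
\end{theorem}

\subsubsection{Methodology}
We build channels in which the conditional entropy offers a very small reward. The output entropy then acts as a constraint: the reward is worth collecting only if the output stays i.i.d.\ uniform. The proof has three ingredients.
\begin{itemize}
\item[(i)] Six random bits of channel state compare consecutive input words of length $N$ with sensitivity $2^{-O(N)}$. At accuracy $\eps$, the channel can therefore check a machine with $\Theta(\log(1/\eps))$ bits of memory.
\item[(ii)] Uniformity gives one linear equation for each long output word. We make these the equations of flow conservation in a game against random coins.
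\item[(iii)] The game is an interactive proof for a computation that uses $\eps^{-c}$ bits of memory.
\end{itemize}
Storing a word in the bias of a bit goes back to Rabin \cite{rabin}, and testing equality by squaring is standard for probabilistic automata \cite{bc}. Hardness for a fixed local rule is in the spirit of \cite{gi}. The protocol in (iii) is that of \cite{lfkn,shamir}. The upper bound uses the iteration of \cite{arimoto,np}, and saves memory by running few parallel iterations, as in \cite{jjuw}.

\begin{remark}(Scope of the results)
The lower bounds hold uniformly over ${\cal Q}$. The hard channel depends on the instance, through three parameters of $O(\log(1/\eps))$ bits each. We do not exhibit one channel that is hard at every accuracy. The alphabets and $c$ are not optimized.
\end{remark}

Section~\ref{sec:prelim} gives the upper bounds. Section~\ref{sec:construction} constructs the hard channels, and Section~\ref{sec:app} applies the construction to capacity, inputs and codes. Section~\ref{sec:classA} treats Class A, and Section~\ref{sec:concl} concludes.

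\section{Preliminaries: Finite-Horizon Bounds}\label{sec:prelim}

Logarithms are to base two, $H_b$ is the binary entropy, and a \emph{sign} is an element of $\{-1,1\}$. For standard facts of complexity theory we refer to \cite{ab}.

Let $I_n(P,s)$ be the directed information for input $P$ and initial state $s$, and let $M_n=\max_{P,s}I_n(P,s)$. In this section $P$ ranges either over inputs without feedback, in which case $C^*=C$, or over inputs with feedback, in which case $C^*=C^{FB}$. We use the bounds of \cite{gallager,pwg}:
\begin{equation}\label{eq:pwg}
\max_P\min_sI_n(P,s)-\log|{\cal S}|\ \le\ nC^*\ \le\ M_n+\log|{\cal S}| .
\end{equation}
Independent repetitions of a block input $P$ have rate at least $(\min_sI_n(P,s)-\log|{\cal S}|)/n$.

\begin{lemma}(Convergence of the finite-horizon values)\label{lem:sandwich}
Let $k_0=\log(|{\cal X}||{\cal Y}||{\cal S}|)$. For a $\delta$-mixing channel,
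\[
\max_P\min_sI_n(P,s)\ge M_n-k_0/\delta .
\]
Hence $|nC^*-M_n|\le 2k_0/\delta$, and $C^*=\lim_n\max_PI_n(P,s)/n$ for every $s$.
\end{lemma}
\begin{proof}
Let $(P,s)$ attain $M_{n+1}$, and let $P^{xy}$ be the continuation of $P$ after $(X_1,Y_1)=(x,y)$. Conditioning on $(X_1,Y_1,S_1)$ lowers the output entropy by at most $k_0$ and does not raise the conditional entropies. Thus
\[
M_n\le M_{n+1}\le k_0+\E\,I_n(P^{X_1Y_1},S_1).
\]
So for some $(x,y)$, the nonnegative variable $M_n-I_n(P^{xy},S_1)$ has conditional mean at most $k_0$. Every value of $S_1$ has conditional probability at least $\delta$. This gives the first claim, and the others follow from \eqref{eq:pwg}.
\end{proof}

\begin{lemma}(Computation in small memory)\label{lem:algo}
$M_n$ can be computed within $1+\log|{\cal X}|$ using memory polynomial in $n$ and the description length of the channel.
\end{lemma}
\begin{proof}
See Appendix~\ref{app:algo}.
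\end{proof}

Taking $n=\Theta(k_0/(\delta\eps))$ proves Theorem~\ref{thm:main}(a). Repeating the block input of Lemma~\ref{lem:sandwich} proves the second statement of Theorem~\ref{thm:states}.

\section{Construction of the Hard Channels}\label{sec:construction}

\subsection{Coin Games}

A \emph{coin game} has a horizon $T$, positions $g\in\{0,1\}^k$ with levels $\lambda(g)\in\{0,\dots,T\}$, and an initial position $g_0$ of level zero. It has a set of moves $(g,g',i,b)$, where
\[
\lambda(g')=\lambda(g)+1,\qquad 0\le i\le\lambda(g),\qquad b=\pm1 .
\]
The coins $\omega_1,\dots,\omega_T$ are independent uniform signs, and $\omega_0=1$. At position $g$ the player knows $\omega_1,\dots,\omega_{\lambda(g)}$, and may use the move $(g,g',i,b)$ if $\omega_i=b$. The player wins on reaching level $T$. The \emph{value} is the largest probability of winning.

Consider a family of games indexed by binary words $w$, and write $\ell=|w|$. The family is \emph{uniform} if $k$ and $\log T$ are $O(\ell)$, and a deterministic machine with $O(\ell)$ memory computes $k,T,g_0,\lambda$ and recognizes the moves.

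\begin{lemma}(Games for exponential space)\label{lem:game}
For every ${\cal L}\in\mathrm{DSPACE}(2^\ell)$ there is a uniform family whose value is $1$ when $w\in{\cal L}$, and at most $1/2$ otherwise.
\end{lemma}
\begin{proof}
See Appendix~\ref{app:game}.
\end{proof}

For the rest of this section we fix a uniform family. The alphabets below depend on the family but not on $w$.

\subsection{From Games to Linear Equations}

A \emph{tag} $z$ is a vector of $2k+2$ signs. It consists of two fields, each having $k$ data entries and a flag. Let $z(g)$ hold $g$ in field $\lambda(g)\bmod 2$, with that flag raised and the other field blank and unflagged. Put $\chi(z)=\prod_iz_i$.

To a move from $g$ to $g'$ we attach a path from $z(g)$ to $z(g')$ that changes one entry at a time. It writes $g'$ in the blank field, raises the flag of that field, lowers the old flag, and clears the old field. The path has at most $2k+2$ edges.

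The \emph{owner} of a tag is the position in its flagged field. If both fields are flagged, it is the position of higher level. Along the path the owner changes exactly once, from $g$ to $g'$.

Fix $J>T+2k+2$. An \emph{episode} is a triple $e=(v,\sigma,r)$ with $v\in\{-1,0,1\}^J$. The vector $v$ has $T$ coin entries, then $2k+2$ tag entries, and then padding equal to zero. There are four types:
\begin{center}
\begin{tabular}{l|llcc}
type & coin entries & tag entries & $\sigma$ & $r$\\ \hline
source & $(0,\dots,0)$ & $z(g_0)$ & $-\chi(z(g_0))$ & $1$\\
edge & $(\omega_1,\dots,\omega_{\lambda(g)},0,\dots,0)$ & $(z+z')/2$ & $\chi(z)$ & $0$\\
sink & any signs & $z(g)$, with $\lambda(g)=T$ & $\chi(z(g))$ & $0$\\
idle & any signs & any signs & $0$ & $0$
\end{tabular}
\end{center}
In an edge episode, $z,z'$ are consecutive tags on the path of a move $(g,g',i,b)$, and the coins are any signs with $\omega_i=b$.

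Let $P_v$ be the law of $J$ independent signs with means $v$. Given a function $\Psi(\omega,z)$, put $\phi=\chi\Psi$, regarded as a function of $J$ signs that ignores the padding. Since $\chi(z')=-\chi(z)$ on an edge,
\begin{equation}\label{eq:pairing}
\sigma P_v(\phi)=
\begin{cases}
-\E\,\Psi(\omega,z(g_0)) & \text{(source)},\\
\tfrac12\E\big[\Psi(\omega,z)-\Psi(\omega,z')\,\big|\,\omega_1,\dots,\omega_{\lambda(g)}\big] & \text{(edge)},\\
\Psi(\omega,z(g)) & \text{(sink)}.
\end{cases}
\end{equation}
Define $\psi_\phi(e)\triangleq r-\sigma P_v(\phi)$ and $\Delta\triangleq 2^{-2k-2}/(2+4T(k+1))$.

\begin{lemma}(Flows and potentials)\label{lem:flow}
\begin{itemize}
\item[(a)] If the value is $1$, there is a random episode for which $\E P_v$ is uniform, $\E\,\sigma P_v=0$ and $\E r=\Delta$.
\item[(b)] If the value is at most $1/2$, there is $\phi$ with $|\phi|\le2$ and $\psi_\phi(e)\le0$ for every episode $e$.
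\end{itemize}
\end{lemma}
\begin{proof}
(a) Take a deterministic strategy that always wins. For each $\omega$, give weight $1$ to the source, weight $2$ to each edge episode along the play, and weight $1$ to its sink. Then average over $\omega$.

The move made at level $t$ depends only on $\omega_1,\dots,\omega_t$. So the weighted averages of $P_v$ and of $\sigma P_v$ are unchanged if we replace the zero coin entries by the true coins. After this replacement, the weighted sum of $\sigma P_v$ telescopes to zero for each $\omega$.

The total weight for each $\omega$ is at most $2+4T(k+1)$. Hence the weighted average of $P_v$ is at most $\Delta^{-1}$ times the uniform law. Multiply all weights by $\Delta$, and fill the remainder of the uniform law with idle episodes.

(b) Let $U(g,\omega)$ be the optimal winning probability from $g$, given $\omega_1,\dots,\omega_{\lambda(g)}$. Put $\Psi(\omega,z)=2(U(g,\omega)-1)$, where $g$ is the owner of $z$, and $\Psi=0$ on tags without an owner. In \eqref{eq:pairing}, the source gives at least $1$ and a sink gives $0$. An edge gives $0$ unless the owner changes. If it changes, the result is nonnegative by the optimality of $U$.
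\end{proof}

\subsection{The Channel State}

\subsubsection{A generator of episodes}
A nondeterministic one-tape machine with $O(\ell)$ cells can output exactly the episodes. It guesses the type, together with the move and the edge, or the final position. It checks this guess, and falls back on the idle type if the check fails. It then emits $v_1,v_2,\dots$, guessing the free signs as it goes, and keeps $(\sigma,r)$ in its finite control. In every type the free signs precede the zeros. Therefore:
\begin{equation}\label{eq:commit}
\text{once the first zero is emitted, the whole episode is determined.}
\end{equation}

Let $N$ be a fixed multiple of $\ell$, large enough that the machine fits in $N$ cells and makes fewer than $2^N$ steps between emissions. Take $J=2^N$, enlarging $N$ if necessary. Add a $2N$-bit counter on two extra tracks, incremented at every step. The machine waits to emit until the low track overflows. An episode then takes exactly $4^N$ steps, with an emission at every $2^N$-th step.

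A step is described by three words of length $N$: the \emph{header} $h$, which is $w$ padded with blanks, and the \emph{old} and \emph{new} configurations. It also has a label $(v,\sigma,r)$. Here $v$ is the emitted symbol, or zero if there is no emission, and $(\sigma,r)=(0,0)$ except at the last step. We require that a step with counter zero starts from the initial configuration determined by the header, and that the last step returns to it.

Read column by column and followed by the label, the legal steps for all headers form a regular language. Fix a deterministic automaton for it. A \emph{control letter} consists of a column or a label, a state of the automaton, and a parity bit. Letters carrying a label are \emph{end letters}, and their automaton state must be accepting. Column letters are given the label $(0,0,0)$. Let $\Sigma$ be the set of control letters.

A pair of consecutive letters is \emph{allowed} if it obeys two rules. The automaton state is updated correctly, restarting after an end letter, and the parity changes exactly after an end letter. A \emph{row} is a maximal segment of letters that ends with an end letter and contains no other. An episode occupies $L\triangleq4^N(N+1)$ letters.

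\subsubsection{Registers}
Identify the symbols of headers and configurations with $1,\dots,\Gamma$, and let $B=2\Gamma+1$. For a word $u$ of length $m$, put
\[
\val(u)=\sum_{j=1}^mu_jB^{j-m-1}\in[0,1/2).
\]
If $u\ne u'$ and $|u'|=N$, the two expansions differ among their first $N+1$ digits. Hence
\begin{equation}\label{eq:sep}
|\val(u)-\val(u')|\ge B^{-N-1}/2 .
\end{equation}

A \emph{register} holds a sign $\xi$. To \emph{feed} it a number $x$, with $|x|\le\Gamma$, is to replace $\xi$ by a random sign of mean $(\xi+x)/B$. To \emph{reset} it is to draw a fresh uniform sign. In either case each outcome has probability at least $1/6$. After a reset, feeding the symbols of $u$ gives mean $\val(u)$.

The channel state consists of a letter $\alpha$ and three pairs of registers. The two registers $\xi,\xi'$ of a pair receive the same instructions and use independent randomness. The cost $c(s,a)$ of letter $a$ in state $s$ is the sum of the following contributions, all read before the state is updated.
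\begin{itemize}
\item \emph{Local test.} Let $f(\alpha,a)$ indicate that the pair $(\alpha,a)$ is not allowed. The contribution is $2f(\alpha,a)-|\Sigma|^{-1}\sum_{\alpha'}f(\alpha',a)$. The next $\alpha$ is $a$ with probability $1/2$, and is uniform on $\Sigma$ otherwise. At time $t$, the mean contribution is $f(a_{t-1},a_t)$.
\item \emph{Header test.} A column letter feeds its header symbol to the first pair. An end letter contributes $(\xi-\theta)(\xi'-\theta)$, where $\theta=\val(h)$, and resets the pair.
\item \emph{Link tests.} There is one pair for each $j\in\{0,1\}$. A column letter of parity $j$ feeds it its new symbol, and an end letter of parity $j$ feeds it $0$. A column letter of parity $1-j$ feeds it $-B^{-N-1}$ times its old symbol. An end letter of parity $1-j$ contributes $\xi\xi'$ and resets the pair.
\end{itemize}
Thus $|c|\le6$, and the state kernel satisfies
\[
p(s'|s,a)\ge\delta\triangleq6^{-6}/(2|\Sigma|).
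\]

Fix a sequence of letters and an initial state. Each register is reset as soon as it is read, and $\alpha$ is drawn afresh at every time. So \emph{the costs at different times are independent}.

Let $d_t=d_t(a^t)$ be the mean cost at time $t$, computed as if a fixed end letter had been sent at time $0$ and all registers had then been reset. This is the true mean cost at all but at most four times. It is an indicator plus a sum of squares, so $d_t\ge0$.

Put $\kappa\triangleq B^{-4N-4}/4$, and call a row \emph{faulty} if $d_t\ge\kappa$ at one of its letters.

\begin{lemma}(The tests check the generator)\label{lem:tests}
A row that is not faulty is a legal step with header $h$. If two consecutive rows are not faulty, the new configuration of the first is the old configuration of the second. For a legal computation, $d_t=0$ after the first row.
\end{lemma}
\begin{proof}
The local tests make a nonfaulty row a legal step for some header $u$. They also ensure that the preceding end letter has the opposite parity. The header test has mean $(\val(u)-\theta)^2$, so $u=h$ by \eqref{eq:sep}.

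For two such rows, the link test read at the end of the second has mean
\[
B^{-2N-2}\big(\val(\text{new})-\val(\text{old})\big)^2 .
\]
This is zero if the configurations agree, and at least $\kappa$ otherwise. The last claim follows from the same formulas.
\end{proof}

\subsection{The Channel and Its Directed Information}

Put $\gamma=\delta/56$, and let $\eta=2^{-b\ell}$, where $b$ is a fixed integer so large that
\begin{equation}\label{eq:eta}
\eta\le\min\{\kappa/72,\ \Delta/(8L^2)\}.
\end{equation}
Set $\eps_w\triangleq\gamma\eta^2L=2^{-\Theta(\ell)}$.

The input is $(a,u^1,u^2,u^3)$, where $a\in\Sigma$ has label $(v,\sigma,r)$ and the $u^i$ are signs. The output consists of five signs $(V,\Theta,O^1,O^2,O^3)$. Given the input and the state, they are independent of each other and of the next state.
\begin{itemize}
\item $V,\Theta,O^1,O^2$ have means $v$, $\sigma$, $(1-|v|)u^1$ and $(1-|\sigma|)u^2$.
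\item $O^3$ is $u^3$ flipped with probability $\frac14+\gamma(c(s,a)-\eta r)$, which lies in $[\frac18,\frac38]$.
\end{itemize}
Exactly two of the first four signs are pure noise, and the other two are deterministic. The channel is $\delta$-mixing. It depends on $w$ only through $\theta$, $B^{-N-1}$ and $\eta$, so it has a description of $O(\ell)$ bits, computable in polynomial time.

Let $C_0=3-H_b(1/4)$, and let ${\cal D}_n=5n-H(Y^n)$ be the divergence of the output from the uniform law. Write $(v_t,\sigma_t,r_t)$ for the label of $a_t$. Below, $O(1)$ denotes a quantity bounded in $n$.

For a fixed input sequence the costs are independent, so the outputs are independent. Therefore, for every input, with or without feedback,
\[
I(X^n\to Y^n)=3n-{\cal D}_n-\sum_t\E H_b\big(\tfrac14+\gamma(d_t-\eta r_t)\big)+O(1).
\]
Since $\frac12\le H_b'\le3$ on $[\frac18,\frac38]$, we obtain
\begin{equation}\label{eq:upper}
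I(X^n\to Y^n)\le nC_0-{\cal D}_n-\frac\gamma2\sum_t\E d_t+3\gamma\eta\sum_t\E r_t+O(1).
\end{equation}
When the letters form a legal computation, we also obtain
\begin{equation}\label{eq:lower}
I(X^n\to Y^n)\ge nC_0-{\cal D}_n+\frac{\gamma\eta}2\sum_t\E r_t-O(1).
\end{equation}

Split $a^n$ into rows and an unfinished remainder. A \emph{run} is a maximal sequence of consecutive nonfaulty rows. An \emph{attempt} starts at each nonfaulty row with counter zero. It continues until it has $4^N$ rows, in which case it is \emph{complete}, or until its run ends. By Lemma~\ref{lem:tests}, a complete attempt generates an episode.

\begin{theorem}(Capacity of the constructed channel)\label{thm:core}
\begin{itemize}
\item[(a)] If the game has value $1$, then $C\ge C_0+4\eps_w$.
\item[(b)] Let $|\phi|\le2$. For every input with feedback,
\begin{equation}\label{eq:master}
I(X^n\to Y^n)\le n(C_0+\eps_w)-\frac{{\cal D}_n}2+3\gamma\eta\,\E\sum_{e}\psi_\phi(e)+O(1),
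\end{equation}
where $e$ ranges over the episodes of the complete attempts.
\item[(c)] If the game has value at most $1/2$, then $C^{FB}\le C_0+\eps_w$.
\end{itemize}
\end{theorem}
\begin{proof}
(a) Send the computations of independent episodes drawn as in Lemma~\ref{lem:flow}(a), with independent uniform $u^i_t$. This uses no feedback. Since $\E P_v$ is uniform and $\E\,\sigma P_v=0$, the pairs $(V_t,\Theta_t)$ are i.i.d.\ uniform. The signs $O_t^i$ are uniform and independent of these pairs and of each other. Thus ${\cal D}_n=0$. By \eqref{eq:lower} and \eqref{eq:eta},
\[
C\ge C_0+\gamma\eta\Delta/(2L)\ge C_0+4\eps_w .
\]

(b) For $t\ge L$, let $\phi_t$ be $\phi$ evaluated at the outputs $V_{t-L+jL/J}$, $1\le j\le J$. Put $\phi_t=0$ for $t<L$. Since $\phi$ ignores the padding, $\phi_t$ is a function of $V^{t-1}$, and $\E\,\sigma_t\phi_t=\E\,\Theta_t\phi_t$.

Let $F\le\kappa^{-1}\sum_td_t$ be the number of faulty rows. There are at most $F+1$ runs. We claim that
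\begin{equation}\label{eq:account}
\sum_t\E(r_t-\Theta_t\phi_t)\le\E\sum_e\psi_\phi(e)+12\,\E(F+1).
\end{equation}

To prove this, realize $V_t$ as $v_t$ when $v_t\ne0$, and as $\zeta_t$ otherwise, where $\zeta_1,\zeta_2,\dots$ are independent uniform signs. Say that an attempt \emph{commits} at time $\tau$ if its first zero is emitted at $\tau$. This event is determined by $a^\tau$. By \eqref{eq:commit}, so are the episode $e=(v,\sigma,r)$ and the times at which its remaining symbols are due.

Form $\hat V$ from $v$ by replacing each zero with $\zeta$ at its due time, whether or not the attempt is completed. All these times are at least $\tau$. So, even with feedback,
\[
\E[r-\sigma\phi(\hat V)\mid a^\tau]=\psi_\phi(e).
\]
Thus the sums of $r-\sigma\phi(\hat V)$ and of $\psi_\phi(e)$ over all committed attempts have the same mean.

Every term in these sums has absolute value at most $3$. Each run contains at most one incomplete attempt. So restricting both sums to complete attempts costs at most $6(F+1)$.

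A complete attempt ending at time $t$ has $r-\sigma\phi(\hat V)=r_t-\sigma_t\phi_t$. Any other nonzero term $r_t-\sigma_t\phi_t$ comes from a faulty row, or from the last step of a computation whose start is not in the run. There are at most $2F+1$ such terms. This proves \eqref{eq:account}.

Now insert \eqref{eq:account} into \eqref{eq:upper}. The terms in $d_t$ have a nonpositive total coefficient, because $36\eta\le\kappa/2$. Let $m_t=\E[\Theta_t|Y^{t-1}]$. The chain rule and Pinsker's inequality give ${\cal D}_n\ge\frac12\sum_t\E m_t^2$. Moreover,
\[
3\gamma\eta\,\E\,\Theta_t\phi_t\le6\gamma\eta\,\E|m_t|\le\tfrac14\E m_t^2+36\gamma^2\eta^2\le\tfrac14\E m_t^2+\eps_w .
\]
Summing over $t$ gives \eqref{eq:master}.

(c) Apply (b) with the function of Lemma~\ref{lem:flow}(b).
\end{proof}

\section{Applications to Capacity, Inputs and Codes}\label{sec:app}

Choose ${\cal L}_0\in\mathrm{DSPACE}(2^\ell)$ that is EXPSPACE-complete and is not in $\mathrm{DSPACE}(2^{\ell/2})$. A disjoint union of a padded complete language and a language from the space hierarchy theorem has both properties.

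Use one extra index bit to merge the games for ${\cal L}_0$ and the games of Section~\ref{sec:states} into a single uniform family. The alphabets and $\delta$ that Section~\ref{sec:construction} gives for this family define ${\cal Q}$.

\subsection{Proof of Theorem~\ref{thm:main}(b) and (c)}

Compute a rational $R\in[C_0+\eps_w,C_0+2\eps_w]$ with $O(\ell)$ bits. By Lemma~\ref{lem:game} and Theorem~\ref{thm:core}, $C\ge R+\eps_w$ if $w\in{\cal L}_0$, and $C^{FB}\le R$ otherwise. Completeness of ${\cal L}_0$ gives (b).

Approximating either capacity within $\eps=\eps_w/3=2^{-\Theta(\ell)}$ therefore decides ${\cal L}_0$. Memory less than $\eps^{-c}$, for a small enough $c$, would put ${\cal L}_0$ in $\mathrm{DSPACE}(2^{\ell/2})$. Time polynomial in $1/\eps$ would put it in EXP. This proves (c).\qed

\subsection{Proof of Theorem~\ref{thm:states}}\label{sec:states}

Let $m=2^\ell$. For $x,y\in\{-1,1\}^m$, put $\ip(x,y)=\prod_i\max(x_i,y_i)$. This is a Hadamard matrix, of operator norm $2^{m/2}$. Its use below is the discrepancy argument of \cite{cg}.

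Consider the game that first waits for $2m$ coins $(\omega',\omega'')$ and then computes $\ip(\omega',\omega'')$, reading one coin per move. A position consists of the level, the running product and the last coin read. Before level $T=4m$ there is always exactly one available move. The family is uniform and the value is $1$, so $C\ge C_0+4\eps_w$.

Let $\out(g,\omega)$ be the final product reached from position $g$. Take
\[
\Psi(\omega,z)=-\out(g,\omega)\,\ip(\omega',\omega''),\qquad g\text{ the owner of }z,
\]
and $\Psi=0$ on tags without a valid owner. By \eqref{eq:pairing}, $\psi_\phi$ vanishes on source, edge and idle episodes. On a sink it equals the product stored in $g$, times $\ip(\omega',\omega'')$.

Fix a $K$-state input and a time $t\ge L$. Let $V'$ and $V''$ be the outputs $V$ at the first $m$ and the next $m$ emission times of the window $(t-L,t]$. Let $\Xi_t$ be the stored product if a complete attempt of sink type ends at $t$, and zero otherwise. Then
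\[
\sum_e\psi_\phi(e)=\sum_t\Xi_t\,\ip(V',V'').
\]

Cut time at the moment $u$ when the last entry of $V'$ is emitted. Let $Z$ consist of $A_u$, $S_u$ and the last $N+1$ letters. It takes at most $K'=K|{\cal S}||\Sigma|^{N+1}$ values, and the past and future are independent given $Z$.

The type and the position $g$ are chosen before time $u$. The legality of the later rows depends only on those rows and on $Z$. So, given $Z$, we can write $\Xi_t=\Xi'\Xi''$, where $\Xi'$ depends on the past, $\Xi''$ depends on the future, and both are bounded by $1$.

Let $\tau_t$ be the total variation distance of $(V',V'')$ from uniform. For each value of $Z$, at most $2^{3m/4}$ words have conditional probability greater than $2^{-3m/4}$. Call these words heavy. The probability that $V'$ is heavy is at most $\tau_t+K'2^{-m/4}$, and the same holds for $V''$.

On the remaining event, the conditional mean of $\Xi_t\ip(V',V'')$ has the form $\sum_{x,y} f'(x)f''(y)\ip(x,y)$, with $\|f'\|_2^2,\|f''\|_2^2\le2^{-3m/4}$. Its absolute value is at most $2^{-m/4}$. Hence
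\[
\E\,\Xi_t\ip(V',V'')\le2\tau_t+3K'2^{-m/4}.
\]

The windows split into $L$ families of disjoint windows. Superadditivity of divergence from a product law and Pinsker's inequality give $\sum_t\tau_t^2\le L{\cal D}_n$. Also,
\[
6\gamma\eta\tau_t\le\frac{\tau_t^2}{2L}+18\gamma^2\eta^2L\le\frac{\tau_t^2}{2L}+\eps_w .
\]
By \eqref{eq:master}, the rate of the input is at most $C_0+2\eps_w+K'2^{-m/4}$.

A rate of at least $C-\eps_w$ therefore requires $K'\ge\eps_w2^{m/4}$, that is,
\[
\log K\ge2^\ell/4-O(\ell).
\]
Given $\eps$, take the largest $\ell$ with $\eps_w\ge\eps$. Since $\eps_w=2^{-\Theta(\ell)}$, the theorem follows.\qed

\subsection{Proof of Corollary~\ref{cor:codes}}

Given $w$, build the channel and the threshold $R$ as above. Let $\eps$ be a small constant multiple of $\eps_w$. Merlin sends the circuits of a code of block length $n\ge1/\eps$ and rate $R'\ge R+\eps_w/2$. Arthur simulates it $O(\eps^{-2})$ times, and accepts if the observed error frequency is at most $2\eps$. This takes time $2^{O(\ell)}$.

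If $w\in{\cal L}_0$, the hypothesis supplies a code that passes with high probability. Conversely, any code with error probability at most $3\eps$ satisfies
\[
(1-3\eps)nR'\le M_n+1\le nC^{FB}+2k_0/\delta+1,
\]
by Fano's inequality and Lemma~\ref{lem:sandwich}. Thus $R'\le C^{FB}+O(\eps)$. If $w\notin{\cal L}_0$, no such code has rate at least $R+\eps_w/2$, and Arthur rejects with high probability. Hence ${\cal L}_0\in\mathrm{MA}_{\mathrm{EXP}}$.\qed

\section{Generalization to Channels of Class A}\label{sec:classA}

We now prove Theorem~\ref{thm:classA}. The state must travel in the output without revealing the control letters. We let the encoder mask it, and we use a one-time authentication tag \cite{wc} to penalize incorrect unmasking.

\subsection{The Channel}

Embed ${\cal S}$ in a prime field $\mathbb F_\pi$. Extend $p(\cdot|s,a)$ and $c(s,a)$ by treating the extra elements as a fixed state. Let $G_t$ be i.i.d.\ tables, each with the following independent entries:
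\begin{itemize}
\item a state $G(s,a)$ of law $p(\cdot|s,a)$, for every $(s,a)$;
\item a bit $G'(s,a)$ of mean $\frac12+\gamma(c(s,a)-\eta r(a))$, for every $(s,a)$;
\item a uniform element $\rho$ of $\mathbb F_\pi$.
\end{itemize}
The input consists of a control letter $a$, four signs $u^1,\dots,u^4$, and four field elements $\mu,\nu,\mu',\n$-free notation being avoided, written $\mu,\nu,\bar\mu,\bar\nu$. The output is $(G,\tilde S,\tilde T,V,\Theta,O^1,\dots,O^4)$. With $s_t=\tilde S_{t-1}-\bar\mu_t$, set
\[
\tilde S_t=G_t(s_t,a_t)+\mu_t,\qquad\quad\tilde T_t=\rho_t\mu_t+\nu_t .
\]
The signs $V,\Theta,O^1,O^2$ are as before. The sign $O^3_t$ is $u^3_t$, unless $G'_t(s_t,a_t)=1$, in which case it is pure noise. The sign $O^4_t$ is $u^4_t$ if the check $\tilde T_{t-1}=\rho_{t-1}\bar\mu_t+\bar\nu_t$ succeeds, and is pure noise otherwise.

This is a rational channel $q(y_t|y_{t-1},x_t)$ on fixed alphabets. With probability at least $\delta^\pi$, the map $G_t(\cdot,a_t)$ is constant, and then all later outputs are unaffected by the initial state. So the channel is indecomposable, and $C=\lim_n\max I(X^n;Y^n)/n$ \cite{gallager}.

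Every output can be reached in one step from every previous output. By \cite[Theorem 1]{ssp}, the feedback capacity is the maximum of $I(X;Y|Y')$ over the laws of $(X,Y')$ for which $Y$ and $Y'$ have the same law. This is a concave program of fixed dimension.

\subsection{Proof of Hardness}

Let ${\cal D}_n$ now be the divergence of $Y^n$ from the i.i.d.\ law in which $G$ has its own distribution and all other components are independent and uniform. Put $C_0=2\log\pi+7/2$. Computing the conditional entropies gives
\begin{equation}\label{eq:post}
I(X^n;Y^n)=nC_0-{\cal D}_n-\sum_t\Big(\gamma\,\E\big[c(s_t,a_t)-\eta r_t\big]+{\bf P}\{\text{check }t\text{ fails}\}\Big).
\end{equation}

Fix an input sequence, and call $t\ge2$ \emph{dishonest} if $(\bar\mu_t,\bar\nu_t)\ne(\mu_{t-1},\nu_{t-1})$. Without feedback, $\rho_{t-1}$ is independent of the input. So the check fails with probability at least $1/2$ at a dishonest time, and never at an honest one.

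The sequence $s_t$ follows the kernel $p$, apart from a shift at dishonest times. This kernel contracts total variation by the factor $1-\delta$. Each dishonest time therefore changes $\gamma\sum_t\E c(s_t,a_t)$ by at most $12\gamma/\delta<1/2$, which is less than its penalty.

It follows that \eqref{eq:upper} holds for every input without feedback, and that \eqref{eq:lower} holds for honest inputs whose letters form a legal computation. If the honest encoder draws $\mu_t,\nu_t$ independently and uniformly, then $(\tilde S_t,\tilde T_t)$ are i.i.d.\ uniform and independent of the other output components. So the input of Theorem~\ref{thm:core}(a) again has ${\cal D}_n=0$.

The proof of Theorem~\ref{thm:core}(b) uses only \eqref{eq:upper}, the law of $(V,\Theta)$, and the bound ${\cal D}_n\ge\frac12\sum_t\E m_t^2$. All three remain valid. Thus $C\ge C_0+4\eps_w$ if $w\in{\cal L}_0$, and $C\le C_0+\eps_w$ otherwise.\qed

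\section{Conclusions and Future Directions}\label{sec:concl}

For mixing finite-state channels, approximating capacity or feedback capacity is EXPSPACE-complete, and nearly optimal inputs may need exponentially many states. The block method is therefore optimal up to a polynomial in $1/\eps$, both in the memory needed to evaluate it and in the memory of its input. The efficient solution in \cite{sck} rests on the two terminals sharing the channel state. Theorem~\ref{thm:classA} shows that efficiency is lost when the encoder no longer sees it.

Three questions remain open.
\begin{itemize}
\item[(a)] Is there a single rational mixing channel that is hard at every accuracy?
\item[(b)] Do the lower bounds hold when every output probability is positive? Our channels have noiseless components.
\item[(c)] Without feedback, can the capacity of a channel with finite input memory, such as an intersymbol interference channel, be computed in time polynomial in $1/\eps$?
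\end{itemize}

\appendices

\section{Proof of Lemma~\ref{lem:algo}}\label{app:algo}

Fix the initial state and let $I^*=\max_PI_n(P,s)$. We treat the feedback case. The case without feedback is the same, with the whole block regarded as one channel use.

Let $W=\prod_tq(y_t|x^t,y^{t-1})$, and consider only histories of positive probability. For an input $P_j$, let $\Lambda_j=\sum_t\log P_j(x_t|x^{t-1},y^{t-1})$, and let $Q_j$ be the output law. Start from the uniform input $P_0$. Given $P_j$, put $U_n=\Lambda_j+\log(W/Q_j)$, and define backward in time
\begin{align*}
u_t(x^t,y^{t-1})&=\sum_{y_t}q(y_t|x^t,y^{t-1})\,U_t(x^t,y^t),\\
U_{t-1}(x^{t-1},y^{t-1})&=\log\sum_{x_t}2^{u_t(x^t,y^{t-1})} .
\end{align*}
Set $P_{j+1}(x_t|x^{t-1},y^{t-1})=2^{u_t-U_{t-1}}$ and $\beta_j=U_0$.

Under every input $P$ we have $\E^Pu_t=\E^PU_t$. Telescoping gives
\[
\beta_j=\E^P\big[\log(W/Q_j)+\Lambda_j-\Lambda_{j+1}\big].
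\]
For $P=P_{j+1}$, data processing for divergence gives $\beta_j\le I_n(P_{j+1},s)\le I^*$. For an optimal $P$, we get $\beta_j\ge I^*+\E^P[\Lambda_j-\Lambda_{j+1}]$. Since $\Lambda_0=-n\log|{\cal X}|$ and $\Lambda_n\le0$,
\[
I^*-\log|{\cal X}|\ \le\ \frac1n\sum_{j<n}\beta_j\ \le\ I^* .
\]

Work with $\log Q_j$ in place of $Q_j$. The computation is then a circuit of depth $O(n^2)$, whose gates are indexed by $j$, $t$ and a history. Each gate forms a signed sum of $O(n)$ values, an average, or the logarithm of a sum of exponentials. Its coefficients are computable in polynomial time.

Each gate is $O(n)$-Lipschitz in the supremum norm, so polynomially many digits suffice throughout. Depth-first evaluation stores one index and one accumulator per level, which takes polynomial memory. Finally, maximize over the initial state.\qed

\section{Proof of Lemma~\ref{lem:game}}\label{app:game}

We use the protocol of \cite{lfkn,shamir}, keeping track of the verifier's memory.

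\subsection{Arithmetization}

Take a deterministic one-tape machine for ${\cal L}$ that, on acceptance, loops in a unique configuration $b^*$. Encode configurations by $m=O(2^\ell)$ bits, with a constant number of bits per cell. The new content of a cell is a function of three adjacent cells; extend this function arbitrarily to invalid encodings.

Let $F_0(a,b)$ be the product, over the cells, of the multilinear indicator that this cell of $b$ is the correct update of $a$. It has degree at most $3$ in each variable. Put $\eq(u,a)=\prod_i(u_ia_i+(1-u_i)(1-a_i))$, and define
\begin{align*}
H(a,b,c,e,u,v)&=(1-e)\eq(u,a)\eq(v,c)+e\,\eq(u,c)\eq(v,b),\\
F_j(a,b)&=\sum_{c\in\{0,1\}^m}\ \prod_{e\in\{0,1\}}\ \sum_{u,v\in\{0,1\}^m}H(a,b,c,e,u,v)\,F_{j-1}(u,v).
\end{align*}
For Boolean arguments, $F_j(a,b)=\sum_cF_{j-1}(a,c)F_{j-1}(c,b)$, which indicates that $a$ leads to $b$ in $2^j$ steps. So $F_m(a_w,b^*)$, with $a_w$ the initial configuration, is $1$ if $w\in{\cal L}$ and $0$ otherwise.

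The full expression has $R=m(3m+1)$ sum and product operators, each over one variable. Since $H$ is multilinear, every subexpression has degree at most $4$ in each free variable.

\subsection{The Protocol}

Let $2^h$ be the least power of two that is at least $8R$, and work modulo a prime between $2^h$ and $2^{h+1}$. The verifier holds a claimed value $z$, initially $1$, and removes the operators from the outside in.

At an operator, the player names a polynomial $f$ of degree at most $4$. The verifier checks that $f(0)+f(1)=z$ for a sum, or that $f(0)f(1)=z$ for a product. It then reads $h$ fresh coins as a number $x$, assigns $x$ to the variable, and sets $z=f(x)$.

On reaching a factor $H$, the player names $z'$. The verifier checks that $Hz'=z$ and sets $z=z'$. At the end, it checks that $z$ is the value of $F_0$.

If $w\in{\cal L}$, the true answers always pass. Otherwise the first claim is false. A false claim stays false at a factor $H$, and it becomes true at an operator with probability at most $4/2^h$. So the player succeeds with probability at most $1/2$.

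\subsection{The Game}

The verifier stores a constant number of field elements and counters, which is $O(\ell)$ bits. It does not store the assigned values. Allot to each stage of the protocol a fixed number $2^{O(\ell)}$ of levels, so that every assigned value lies at a known place among the past coins.

Both $F_0$ and each $\eq$ are products of $O(m)$ factors that involve $O(1)$ variables each. The verifier evaluates them with a running product, rereading one past coin per move. The bits of $a_w$ and $b^*$, and the prime, are computable in $O(\ell)$ memory.

Take as positions the configurations of the verifier together with the level. The player's choices supply the messages, and a failed check leaves no move. Coins that the protocol does not use are independent of those it uses, so they do not help the player. This is a uniform family with the required values.\qed

\end{document}
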